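# The rotor walk in the uniform spanning tree of $\mathbb Z^3$ has a Brownian trajectory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rotor walk is the deterministic counterpart of the Aldous–Broder chain: the successive exits from each vertex follow a fixed cyclic order. We take its initial rotors from the uniform spanning tree of $\mathbb Z^3$, oriented toward infinity. We prove that, for every choice of the cyclic orders, the rescaled trajectory converges to Brownian motion as a curve modulo time parametrization. The main step shows that the trajectory reveals almost nothing about where distant branches of the initial tree end. It uses local patterns, which we call shields, where a rotor can redirect a macroscopic branch without being seen by the walker.

## 1 Introduction

Fix, at each $v\in\mathbb Z^3$, a cyclic permutation $\pi_v$ of the six neighbours of $v$. A *configuration* $\rho$ assigns to each vertex $v$ a neighbour $\rho(v)$, its *rotor*. The *branch* of $y$ is the path $y,\rho(y),\rho^2(y),\dots$, and we write $y\to v$ ("$y$ flows to $v$") if it contains $v$. The vertices flowing to $v$ form the *past* of $v$. A *directed path* is a path that follows the rotors.

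**Definition 1.** The rotor walk from $(X_0,\rho_0)$ is defined as follows. The configuration $\rho_{t+1}$ is obtained from $\rho_t$ by applying $\pi_{X_t}$ to the rotor at $X_t$, and $X_{t+1}=\rho_{t+1}(X_t)$.

The rotors at visited vertices form the last exit tree of the path, as in the Aldous–Broder chain [1, 2]. In the language of Fredes and Marckert [7], every heap of outgoing edges is now periodic.

In a finite cube $\Lambda$, walks and branches stop on leaving $\Lambda$, and a configuration without cycles is called a *forest*. As $\Lambda\uparrow\mathbb Z^3$, the uniform forest converges to the uniform spanning tree oriented toward infinity, whose law we denote by $\mathsf{UST}$. The uniform forest is the steady state of the Eulerian walkers of Priezzhev, Dhar, Dhar and Krishnamurthy [12]:

**Theorem 2** ([9, Lemma 3.11], [4, Section 3]). *If $\rho_0$ is a uniform forest of $\Lambda$, then so is the final configuration, and the expected number of visits to each vertex is that of simple random walk.*

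This determines one-point averages. Our result determines the law of the curve. The distance between two curves is the infimum, over increasing reparametrizations, of their uniform distance.

**Theorem 3.** *Let $\rho_0$ have law $\mathsf{UST}$, let $X_0=0$, and let the orders $(\pi_v)$ be arbitrary. As $R\to\infty$, the curve $X/R$, stopped on leaving $(-1,1)^3$, converges in law to Brownian motion stopped on leaving $(-1,1)^3$.*

- Chan [4] proved that this walk is transient. Chan, Greco, Levine and Li [5] proved invariance principles for walks with local memory under a martingale condition, which excludes rotor walks. For independent rotors on $\mathbb Z^2$ the walk is not diffusive: Bou-Rabee and Peres [3] proved that its range grows like $t^{2/3}$. We know of no earlier published Brownian limit for the rotor walk on $\mathbb Z^3$.
- The proof also shows that the walk hits a cube of radius $r$ at distance $R$ with probability at most $Cr/R$.
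- The theorem concerns the curve only. We do not prove that the number of steps, divided by $R^2$, converges to the Brownian clock.

Here is the plan. Given a piece of trajectory, the likelihood of the walk's starting point is harmonic off the piece (Corollary 5). In dimension three the piece is not polar, so we must show that this likelihood is asymptotically harmonic across it too (Proposition 11). Its Laplacian is a sum over changes of one rotor. Changes that move a large past can be carried out inside shields. The other changes produce a noise, which disappears on averaging over scales. The likelihood then gives martingales for the reversed walk, which we use as in [11]. The viewpoint of sparse explorations and pivotal sites comes from noise sensitivity [8, 15].

We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the Euclidean norm, $Q(y,r)=\{v:|v-y|\le r\}$ and $\Delta f(v)=\sum_{a\sim v}(f(a)-f(v))$. Integer parts are omitted. Constants never depend on $\Lambda$ or on $(\pi_v)$.

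### 1.1 Three facts from combinatorics

A *$z$-forest* is a configuration of $\Lambda$ all of whose cycles contain $z$. In a $z$-forest we stop branches at $z$. Let $\mu_z$ be counting measure on $z$-forests, divided by the number of forests. By the matrix tree theorem, its mass is the Green function $G_\Lambda(z,z)\le C$.

The first fact refines Theorem 2. Its proof is the backward reading of heaps used in [7, 9].

**Lemma 4.** *For the walk started at $x$ in a uniform forest, and any function $F$,*
$$\mathbb E_x\sum_{t:X_t\in\Lambda}F(X_t,\rho_t)=\sum_z\int F(z,\rho)\,1_{x\to z}\,d\mu_z(\rho).$$

*Proof.* Consider the pairs $(z,\rho)$ where $\rho$ is a $z$-forest and $x\to z$. A step that stays in $\Lambda$ preserves this set. A predecessor of $(z,\rho)$ in the set is obtained by turning back the rotor at a vertex $y$ such that $\rho(y)=z$, $x\to y$, and $y$ lies on every cycle.

If $\rho$ has a cycle, $y$ must precede $z$ on it. If $\rho$ has no cycle and $z\ne x$, then $y$ must precede $z$ on the branch of $x$. Thus every pair has exactly one predecessor, except the pairs $(x,\text{forest})$, which have none. Every rotor walk eventually leaves $\Lambda$, so there are no periodic orbits. Each pair therefore occurs exactly once. ∎

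In a $z$-forest define the *label* $V_v=1_{v\to z}$, equal to $0$ outside $\Lambda$, and put $\psi_v=\sum_{a\sim v}(V_v-V_a)$. Let $v\ne z$. If $V_a\ne V_v$, then $a$ does not flow to $v$. The *flip* $(v,a)$, which sets $\rho(v)=a$, then gives another $z$-forest, and it changes exactly the labels in the past of $v$. Pairing each flip with its inverse gives the second fact:
$$\psi_v\text{ has mean zero given all rotors other than }\rho(v).\tag{1}$$

For a finite path $\gamma$ starting at $z$, set
$$H_\gamma(y)=\mu_z(\text{the walk from $z$ begins with }\gamma,\ y\to z).$$
Lemma 4 and (1) give the following.

**Corollary 5.** *$H_\gamma(y)$ is the expected number of occurrences of $\gamma$ in the walk started at $y$. The function $H_\gamma$ is harmonic on $\Lambda\setminus\gamma$ and vanishes outside $\Lambda$.*

**Lemma 6.** *Start the walk at $z$ in a $z$-forest $\rho$.*

*(i) If it uses the edge $(y,\rho(y))$, $y\ne z$, before repeating any directed edge, then it has visited the whole past of $y$.*

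*(ii) Before repeating a directed edge, it visits the whole past of $z$.*

*Proof.* The edge $(y,\rho(y))$ is the sixth exit from $y$. So $y$ has been entered along all six incoming edges, and (i) follows by induction. The first repetition is a seventh exit after at most six entries. It thus occurs at $z$, after all edges into $z$ have been used. Now apply (i). ∎

## 2 Estimates on the forest

Call a probability measure *free in $A$* if it is the uniform measure on forests, or on $z$-forests with $z\notin A$, conditioned on an event determined by the rotors outside $A$. When some rotors are fixed, Wilson's algorithm [16] applies to the chain that follows these rotors and is a simple random walk elsewhere.

**Lemma 7.** *For $r\ge10$, any two measures free in $Q(y,2r)$ give comparable probabilities, up to a universal factor, to every configuration on $Q(y,r)$. In particular, these probabilities are comparable to those under $\mathsf{UST}$.*

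*Proof.* Fix the rotors outside $D=Q(y,2r)$ and an acyclic configuration $\alpha$ on $Q(y,r)$. The probability of $\alpha$ is proportional to $\det(I-P_\alpha)$, where $P_\alpha$ is the corresponding killed chain. Let $\Sigma=\{|v-y|=3r/2\}$. For $u,u'\in\Sigma$, let $K_\alpha(u,u')$ be the probability that the chain from $u$, after first leaving $D$, next meets $\Sigma$ at $u'$. Sorting the loops in $-\log\det(I-P_\alpha)$ gives
$$\det(I-P_\alpha)=\mathrm{Const}\cdot\det(I-P_\alpha|_D)\,\det(I-K_\alpha).$$
The first determinant on the right does not involve the outside rotors. It suffices to show that the order of the second does not depend on $\alpha$.

The chain makes a bounded expected number of excursions from $\Sigma$ to $Q(y,r)$ before leaving $D$. Apply Harnack's inequality to its final exit. We get a measure $\nu$ and a number $q_0$, independent of $u$ and $\alpha$, such that $\nu\le K_\alpha(u,\cdot)\le C\nu$ and $q:=\mathbf 1-K_\alpha\mathbf 1\asymp q_0$. We may assume $\nu\ne0$.

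Put $K_0=K_\alpha-\mathbf 1\nu$. Then $(I-K_0)\mathbf 1=|\nu|\mathbf 1+q\ge c$. Hence $\operatorname{tr}K_0^n\le C(1-c)^{n-1}$ and $\det(I-K_0)\asymp1$. Finally,
$$\frac{\det(I-K_\alpha)}{\det(I-K_0)}=1-\nu(I-K_0)^{-1}\mathbf 1=\frac{\nu(I-K_0)^{-1}q}{|\nu|}\asymp q_0.\qquad∎$$

We use one result on loop-erased walks, due to Kozma and to Sapozhnikov and Shiraishi [13, Lemmas 3.2 and 3.3]. Let $S$ be a simple random walk from $0$, let $1<s<r$, and let $B(v,r)$ denote Euclidean balls. If $v=0$, consider the loop erasures of $S[0,T]$ that leave $B(0,r)$. If $\|v\|>r$, consider those that meet $B(v,s)$, cut at their first visit. Outside an event of probability $C(s/r)^2$, the following holds for all these paths at once: an independent walk from $v$ leaves $B(v,r)$ without hitting the part of the path in $B(v,r)\setminus\overline{B(v,s)}$ with probability at most $(s/r)^c$.

This has two consequences for the loop erasure $\eta$ of $S[0,\infty)$.

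**(E1)** There is $A_0$ such that, for all $n$, with probability at least $1/2$, the path $\eta$ stopped on leaving $Q(0,A_0n)$ is hit with probability at least $1/2$ by a walk started anywhere in $Q(0,n)$ and stopped likewise.

This follows from the case $v=0$, Harnack's inequality and transience.

**(E2)** $\mathbb P(\eta\cap Q(v,s)\ne\emptyset)\le C(s/|v|)^{1+c}$ for $s\ge1$.

Indeed, consider the times at which $S$ leaves $Q(v,2s)$ after a new visit to $Q(v,s)$. Their expected number is at most $Cs/|v|$. After the last one, $S$ must avoid its current loop erasure up to the first visit of that path to $B(v,10s)$. Apply the second case and Harnack's inequality at each of these times.

The next lemma is the net argument of Schramm [14]. Let $A$ have diameter at most $20r$. Consider a forest measure whose fixed rotors, and whose root $z$ if there is one, are at distance more than $r$ from $A$. For $k\ge20$, let $\mathcal N_k$ consist of the points of $\lceil2^{-k}r\rceil\mathbb Z^3$ within distance $100\cdot2^{-k/2}r$ of $A$. We stop at the first $k$ with mesh $1$. Let $T_k$ be the union of the branches from $\bigcup_{j\le k}\mathcal N_j$, a set of at most $C2^{3k}$ points.

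**Lemma 8.** *(i) With probability at least $1-Ce^{-c2^{k/2}}$, every branch from $A$ meets $T_k$ before travelling distance $C2^{-k/2}r$.*

*(ii) $\mathbb P(\text{some vertex of $A$ flows to }z)\le C\max\{\mathbb P(y\to z):\operatorname{dist}(y,A)\le r/2\}$.*

*(iii) Under $\mathsf{UST}$, the maximal number $\Gamma$ of disjoint directed crossings of $Q(0,4r)\setminus Q(0,2r)$ satisfies $\mathbb E\Gamma^2\le C$.*

*Proof.* Run a walk from $y\in\mathcal N_k$, independent of $T_{k-1}$. While travelling distance $2^{-k/2}r$, it passes near $c2^{k/2}$ well separated points of $\mathcal N_{k-1}$. Reveal the rotors around these points one after another. By Lemma 7 and (E1), each time the walk hits the branch of the point with conditional probability at least $c$. It therefore avoids $T_{k-1}$ with probability at most $Ce^{-c2^{k/2}}$. Wilson's algorithm and a union bound over the finer levels give (i).

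For (ii), one of Wilson's walks must hit $z$ itself. If it starts from $\mathcal N_k$, $k>20$, it must first avoid $T_{k-1}$ as above. Apply the Markov property and sum $C2^{3k}e^{-c2^{k/2}}$ over $k$.

For (iii), on the event in (i), each crossing contains a crossing of a thinner shell by a branch of $T_k$. The number of such crossings by one branch is at most that of a simple random walk, which has a geometric tail. Sum over the least valid $k$, using Cauchy–Schwarz. ∎

Call $v$ an *$r$-fork* if a directed path reaches $v$ from distance $r$, and two neighbours of $v$ have disjoint directed paths to distance $r$ that avoid $v$. Let $N_r(A)$ be the number of $r$-forks in $A$.

**Lemma 9.** *There is $\xi\in(0,1)$ such that the following hold under $\mathsf{UST}$.*

*(i) A directed path reaches $Q(v,s)$ from distance $r$ with probability at most $C(s/r)^{1+\xi}$.*

*(ii) For distinct $u,u'\in Q(v,r/10)$, disjoint directed paths reach $u$ and $u'$ from outside $Q(v,r)$ with probability at most $Cr^{-2-\xi}$.*

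*(iii) For a cube $A$ of radius $s\le r$, we have $\mathbb EN_r(A)\le Cs^3r^{-2}$ and $\mathbb EN_r(A)^2\le Cs^{3+\xi}r^{-1-\xi}$.*

*Proof.* (i) Apply Lemma 8(i) to the boundary of $Q(v,r)$, with $2^k$ a small power of $r/s$, and then apply (E2).

(ii) By symmetry, assume that $u$ does not flow to $u'$. Make $u'$ a root, which costs the bounded factor $G(u',u')$. For net points $y,y'$, the branch of $y$ contains $u$ and avoids $u'$ with probability at most $Cr^{-1-c}$, by (E2). Given such a branch, $y'\to u'$ has probability at most $C/r$. Conclude as in (i).

(iii) We first count the $6r$-forks in $Q(0,r)$. Choose $\chi\ge1_{Q(0,r)}$, supported in $Q(0,2r)$, with $|\Delta\chi|\le Cr^{-2}$. Condition on the rotors outside $Q(0,2r)$. They determine at most $\Gamma$ endpoints $x$ of inward crossings of the shell, and at most $\Gamma$ endpoints $w$ of outward crossings.

Fix $x$ and $w$, and use the labels $V_v=1_{v\to w}$. Summation by parts gives $|\sum\chi\psi|\le Cr$. Call a pair $(v,a)$ with $V_a\ne V_v$ illegal if $a\to v$, and legal otherwise. An illegal pair has $V_a=1$ and $V_v=0$. The legal pairs contribute mean zero to $\sum\chi\psi$, as in (1). So the $\chi$-weighted number of illegal pairs has mean at most $Cr$.

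Now multiply the contribution of the legal pairs by $V_x$, and pair each flip with its inverse. The mean of the product is half the mean $\chi$-weighted number of legal flips that change $V_x$. This number therefore also has mean at most $Cr$.

At a fork $v$, the incoming path gives an $x$ that flows to $v$ without meeting the boundary of $Q(0,4r)$. Of the first points at which the two outgoing paths meet this boundary, one, $w$, is not on the branch of the other. For these $x$ and $w$, some neighbour $a$ has $V_a\ne V_v$, and $(v,a)$ is illegal or changes $V_x$. Thus $\mathbb EN_{6r}(Q(0,r))\le Cr\,\mathbb E\Gamma^2$. By translation invariance, a vertex is an $r$-fork with probability at most $Cr^{-2}$.

Two $r$-forks at distance $d$ are both $(d/10)$-forks, and a directed path comes from distance $r$ to within $10d$ of them. By Lemma 7 and (i), this has probability at most $Cd^{-4}(d/r)^{1+\xi}$. Sum over pairs. ∎

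These events are local, so Lemma 7 transfers the bounds to free measures.

**Lemma 10.** *Let $\nu$ be a probability measure on $\Lambda$ with $G_\Lambda\nu\le h_*$. For the rotor walk from any $x$ in a uniform forest,*
$$\mathbb P_x\Big(\sum_t\nu(X_t)\ge h_*+\theta\Big)\le2\exp\big(-c\min(\theta,\theta^2)/h_*\big).$$

*Proof.* Put $h=G_\Lambda\nu$. Following Holroyd and Propp [10], define weights by $\sum_{a\sim v}w_v(a)=0$ and
$$w_v(\pi_va)-w_v(a)=h(\pi_va)-h(v)+\nu(v).$$
With $W(\rho)=\sum_vw_v(\rho(v))$, telescoping gives
$$\sum_t\nu(X_t)=h(x)+W(\rho_{\rm final})-W(\rho_0).$$
Moreover $|w|\le Ch_*$ and $\sum w^2\le C\sum|\nabla h|^2\le Ch_*$. Both configurations are uniform forests, so it suffices to show that $W$ is concentrated.

Let $L=-\Delta/6$ on $\Lambda$, and let $L'$ be obtained by giving the edge $(v,a)$ the weight $e^{\lambda w_v(a)}$, where $|\lambda w|\le1$. The matrix tree theorem gives $\mathbb Ee^{\lambda W}=\det(I+A)$, with $A=L^{-1/2}(L'-L)L^{-1/2}$. Since $\nabla L^{-1/2}$ is bounded and $G_\Lambda(v,v)\le C$, we have $\|A\|_{HS}^2\le C\lambda^2\sum w^2$. Also
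$$\operatorname{tr}A=\sum_{v,a}(e^{\lambda w_v(a)}-1)\,\mathbb P(\rho(v)=a).$$
The inequality $|\det(I+A)|\le\exp(\operatorname{tr}A+\|A\|_{HS}^2/2)$ now gives $\mathbb Ee^{\lambda(W-\mathbb EW)}\le e^{C\lambda^2h_*}$. Take $\lambda=\pm c\min(\theta,1)/h_*$. ∎

## 3 Proof of Theorem 3

### 3.1 A sparse trajectory does not see the labels

For large $R$, set $\zeta=\xi/20$ and
$$D=(\log R)^{2\zeta},\quad\ell=(\log R)^{0.3},\quad s=(\log R)^{0.9},\quad L=(\log R)^{1+\zeta},\quad\theta=(\log\log R)^{-2}.$$

An upward *route* is a self-avoiding path in a vertical coordinate plane, made of at most $3L/\ell$ axis-parallel steps of length $\ell$, which rises by $L$ and whose first vertex is its only lowest one. In each of its $L/\ell$ layers, take the first vertical step and the $D$-neighbourhood of the middle half of that step. The union of these sets is the *tube* of the route. Downward routes are defined symmetrically.

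Given a centre $o$, call a path *crowded* if it visits a fraction at least $\theta$ of some tube in $Q(o,2R)$. The uniform measure on a tube gives mass at most $C/L$ to each horizontal plane, so its potential is at most $C\log L/L$. By Lemma 10,
$$\mathbb P_x(X\text{ is crowded})\le CR^3\,4^{3L/\ell}e^{-c\theta^2L/\log L}=R^{-\omega(1)}.\tag{2}$$

Fix a smooth $\chi_0$ supported in $(-1,1)^3$, and put
$$\chi(v)=\chi_0((v-o)/R),\qquad\Psi=\sum_v\chi(v)\psi_v=-\sum_vV_v\,\Delta\chi(v).$$
The trivial bound is $|\Psi|\le CR$.

**Proposition 11.** *Given $K$ and $\delta>0$, there are $J$ and $\varepsilon_1,\dots,\varepsilon_J\in(0,\delta)$ such that the following holds for all large $R$. Let $\mathbb P$ be a measure on $z$-forests that is free in $Q(o,10R)$. Let $X$ be the rotor walk from $z$, and let $\tau$ be a stopping time up to which no directed edge is repeated. Let $n_j$ count the cells of the grid of mesh $\varepsilon_jR$ that meet $X[0,\tau]\cap Q(o,2R)$, and assume that always*
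$$\sum_j\varepsilon_j^2n_j\le KJ.\tag{3}$$
*Then every function $U$ of $X[0,\tau]$ with $|U|\le1$ satisfies*
$$|\mathbb E[U\Psi]|\le\delta R+R^4\,\mathbb P(X[0,\tau]\text{ is crowded}).$$

The proof occupies Steps 1 and 2. Both use the following decomposition.

Tile space by cubes of side $M\le R$, called *blocks*. The *pattern* of a block sends each vertex of its inner boundary to the first vertex of its branch outside the block. Let $\mathcal G$ record the patterns of the blocks meeting $Q(o,2R)$, and all rotors in the other blocks. Given $\mathcal G$, the configurations in the former blocks are independent, and each is uniform among the acyclic ones with its pattern. The labels in a block depend only on $\mathcal G$ and on the configuration in that block.

Let $\operatorname{rad}(v)$ be the largest distance from $v$ to a vertex of its past. Define $\operatorname{rad}^*(v)$ in the same way, using only boundary vertices of blocks, and set it to $0$ if there are none. Then $0\le\operatorname{rad}-\operatorname{rad}^*\le M$.

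For $r=\varepsilon R$, let $k$ be $0$ on $[0,r]$, $1$ on $[2r,\infty)$, and linear in between. Put
$$\Psi_r^+=\sum_v\chi(v)\,k(\operatorname{rad}v)\,\psi_v.$$
Only $r$-forks contribute. Replacing $\operatorname{rad}$ by $\operatorname{rad}^*$ changes the term of each fork by at most $CM/r$.

### 3.2 Step 1. Large pasts and shields

**Lemma 12.** *For fixed small $\varepsilon$, uniformly in $\mathbb P$, $\tau$ and $U$, and without assuming (3),*
$$|\mathbb E[U\Psi_r^+]|\le o(R)+R^4\,\mathbb P(X[0,\tau]\text{ is crowded}).$$

*Proof.* Take $M=R^{1-\xi/10}$ and $M'=R^{1-\xi/5}$. By Lemma 9(iii), we may use $\operatorname{rad}^*$.

**Nice flips.** Consider a flip $(v,a)$ in a block $B$ such that some branch from $\partial B$ reaches $v$ inside $B$, and the branches of $\rho(v)$ and $a$ are disjoint and avoid $v$ until they leave $B$. Every flip contributing to $\Psi_r^+$ has this form. Put $Q=Q(v,s)$. Let $u_1,u_2$ be the last visits to $Q$ of these two branches before they leave $B$.

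Let $W$ be the union of their parts in $B$ from $u_1$ and $u_2$ onward, and of all branches from $\partial B$, stopped on entering $Q$ or leaving $B$. The flip is *nice* if:

1. $\operatorname{dist}(v,\partial B)>M'$;
2. all branches from $\partial B$ that enter $Q$ before leaving $B$ do so at the same vertex $u_0$;
3. there are an upward route based at a point $t_+$ of the top face of $Q$, and a downward route based at a point $t_-$ of the bottom face, whose $10D$-neighbourhoods avoid $W$, with $t_\pm$ within $s/2$ of the centres of the faces.

The expected number of contributing flips that violate condition 1 is $O(RM'/M)$, by Lemma 9(iii). For condition 2 it is $O(R^3s^6M'^{-2-\xi})$, by Lemma 9(ii). Both are $o(R)$.

For condition 3, the vertices of $W$ near the routes have $\operatorname{rad}\ge\ell$, so it suffices to avoid all such vertices. Above the top face, place $cn$ parallel vertical grids of mesh $\ell$, of width $2n\ell=s$ and height $L$, at mutual distance at least $20\ell$. Call a grid site bad if an incident grid edge passes within $10D$ of a vertex with $\operatorname{rad}\ge\ell$. This event has range $3\ell$ and probability $p\le CD^2\ell^{-\xi}=o(1)$, by Lemma 9(i).

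By Lemma 7, any $N$ given sites are all bad with probability at most $(Cp)^{N/C}$. Counting paths, the probability that every grid has a horizontal crossing, diagonal steps allowed, with fewer than $n$ good sites is at most $e^{-cn^2}=R^{-\omega(1)}$. Otherwise, by planar duality and Menger's theorem, one grid has $n$ disjoint good vertical crossings. The shortest contains a route. The bottom face is treated alike.

Thus $\Psi_r^+$ is within $o(R)$ in $L^1$ of
$$\Phi=\sum_{\text{nice flips}}c(d),\qquad c(d)=\chi(v)\,k(\operatorname{rad}^*v)\,(V_{u_1}-V_{u_2}).$$
Here the *data* $d$ of a flip consist of $v,u_0,u_1,u_2$, the set $W$, and the rotors on $W\setminus\{u_0\}$. The data determine the patterns of $B$ before and after the flip, and $c(d)$ is determined by $d$ and $\mathcal G$. The inverse flip has the same data with $u_1$ and $u_2$ exchanged.

**Shields.** Given $d$, we extend $W$ inside $Q$ to a set $W'$ with prescribed rotors. Put $v_\pm=v\pm e_1$.

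- The four neighbours of $v$ other than $v_\pm$ point to $v$, and $v$ points to $v_+$.
- The vertex $v_\pm$ points to $\pi_{v_\pm}(v)$, so its fifth exit leads to $v$.
- Five disjoint directed paths, of total length at most $Cs$, lead from $u_0$ to $v+e_2$, from $t_\pm$ to $v_\pm$, from $\rho(v_+)$ to $u_1$, and from $\rho(v_-)$ to $u_2$.

These paths exist. Near $v$ they use five distinct vertices at graph distance two from $v$, which can be led apart in boundedly many steps. Since three-dimensional grid boxes are 3-connected, Menger's theorem leads $u_0,u_1,u_2$ apart and away from $\partial Q$ in boundedly many steps. The points $t_\pm$ are far from all of these. The resulting pairs of separated points are then joined one after another by boundedly many straight segments.

When $u_1$ and $u_2$ are exchanged in $d$, we use the same construction, changing only the rotor at $v$ to $v_-$. Every acyclic configuration of $B$ extending $W'$ has the pattern prescribed by $d$. Call it a *shield for $d$* if, for each sign, a fraction at least $\theta$ of the corresponding tube flows to $t_\pm$ inside $B$.

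A uniform extension of $W'$ is a shield with probability $R^{-o(1)}$. To see this, start Wilson's algorithm at the far ends of the two routes. With probability at least $D^{-C}e^{-CL/D}=R^{-o(1)}$, the two walks stay within $D$ of their routes and first meet $W'$ at $t_\pm$.

A path of diameter $D$ has capacity at least $cD/\log D$, as one sees by choosing one of its vertices in each of $D$ parallel planes. So a walk from any vertex of a tube hits the new branch, before moving distance $5D$, with probability at least $c/\log D\ge2\theta$. Read all these walks from Wilson's stacks. The successful fraction is then at least $\theta$ with probability at least $\theta$, independently for the two tubes.

Let $F(W)$ count the forests of $B$ rooted at $W$. There are at most $36F(W)$ nice pairs (configuration, flip) with data $d$. Forgetting rotors shows that $F(W')\ge6^{-Cs}F(W)$. Hence
$$\lambda(d):=\frac{\#\{\text{nice pairs with data }d\}}{\#\{\text{shields for }d\}}\le R^{o(1)},$$
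and $\lambda(d)$ is symmetric in $u_1,u_2$.

**Replacing flips by shields.** Let $\Phi'$ be the sum of $\lambda(d)c(d)$ over all $d$ for which the configuration of the block is a shield. Each block contributes the same conditional mean, given $\mathcal G$, to $\Phi$ and to $\Phi'$. A shield and its centre $v$ determine $d$, and $v$ is an $r$-fork if $c(d)\ne0$. By conditional independence and Lemma 9(iii),
$$\mathbb E(\Phi-\Phi')^2\le R^{o(1)}\sum_B\mathbb EN_r(B)^2\le R^{2+o(1)}(M/R)^\xi=o(R^2).$$

Switching the rotor at the centre of a shield reverses the sign of $\lambda(d)c(d)$. It leaves $U$ unchanged unless the walk visits $v$. It remains to show that such a walk is crowded.

Consider its first visit to $v$. It cannot come from a neighbour whose initial rotor points to $v$, since that neighbour would first have been entered along all six edges, including the one from $v$. So it is the fifth exit from $v_+$ or $v_-$. That vertex has then been entered along all five edges that do not come from $v$. One of these ends the directed path from $t_\pm$. By Lemma 6(i), the walk has visited the past of $t_\pm$, and it is crowded. Since the sum of the absolute values of the terms of $\Phi'$ is at most $R^{3+o(1)}$, the lemma follows. ∎

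### 3.3 Step 2. Small pasts and averaging over scales

*Proof of Proposition 11.* For $r=\varepsilon R$, write $\chi=\sum_b\chi_b$, where $b\in r\mathbb Z^3$, the function $\chi_b$ is bounded and supported in $Q(b,r)$, and $|\Delta\chi_b|\le Cr^{-2}$. Put
$$D_b=\sum_v\chi_b(v)\,(1-k(\operatorname{rad}v))\,\psi_v,\qquad\text{so that}\qquad\Psi=\Psi_r^++\sum_bD_b.$$
Let $B_b$ be the block of side $10r$ centred at $b$. These blocks split into boundedly many classes, each part of a tiling. We have three properties.

- $D_b$ has mean zero given the pattern of $B_b$ and the rotors outside $B_b$. This is (1), because its flips have pasts of radius less than $2r$ and so preserve the pattern.
- $D_b$ is unchanged by a pattern-preserving change in any block disjoint from $B_b$.
- $|D_b|\le Cr+CN_r(Q(b,r))$. By Lemmas 7 and 9, the conditional second moment of $D_b$, given the rotors outside $Q(b,10r)$, is at most $Cr^2$.

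Say that $b$ is *reached* when the walk first enters $Q(b,10r)$. Let $I_b$ be the indicator that this happens by time $\tau$. It is determined by the rotors outside that cube, and so is $U(1-I_b)$. Therefore
$$\mathbb E[U\Psi]=\mathbb E[U\Psi_r^+]+\mathbb E[UZ_r],\qquad Z_r=\sum_bI_bD_b.\tag{4}$$
If $B_b$ and $B_{b'}$ are disjoint, then $\mathbb E[I_bI_{b'}D_bD_{b'}]=0$: average over the block reached later, keeping its pattern fixed. Consequently, for $r_j=\varepsilon_jR$,
$$\mathbb EZ_{r_j}^2\le Cr_j^2\,\mathbb En_j,\qquad\sum_j\mathbb EZ_{r_j}^2\le CKJR^2.\tag{5}$$

We now show that distant scales are almost orthogonal. Let $r'\le r/100$ be two of the scales, with indices $b'$ and $b$. If $b'$ is reached strictly before $b$, the two blocks are disjoint, and that part of the expectation vanishes as above.

Fix $b$ and a class of fine blocks, with σ-field $\mathcal G'$. Let $Z'$ be the sum of $I_bI_{b'}D_{b'}$ over those $b'$ of the class that are reached no earlier than $b$. Then $\mathbb E[Z'\mid\mathcal G']=0$, and $\mathbb EZ'^2\le CKJR^2$ by the argument for (5).

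On the other hand, $D_b$ is nearly $\mathcal G'$-measurable. Indeed,
$$D_b=-\sum V\Delta\chi_b-\sum\chi_b\,k(\operatorname{rad})\,\psi.$$
Replacing $\operatorname{rad}$ by $\operatorname{rad}^*$ for the fine tiling costs $Cr'$ in $L^2$. Both sums then split into conditionally independent contributions of the fine blocks. By Lemma 9(iii),
$$\mathbb E\big(D_b-\mathbb E[D_b\mid\mathcal G']\big)^2\le Cr'^2+C\Big(\frac r{r'}\Big)^3\Big(\frac{r'^6}{r^4}+\frac{r'^{3+\xi}}{r^{1+\xi}}\Big)\le Cr^2\Big(\frac{r'}r\Big)^\xi.$$
Summing over $b$ and over the classes gives
$$|\mathbb E[Z_rZ_{r'}]|\le C\varepsilon^{-2}\sqrt{KJ}\,(r'/r)^{\xi/2}R^2.$$

Choose $J$ large, and then $\varepsilon_1\gg\dots\gg\varepsilon_J$ so that all these cross terms are at most $R^2/J$. By (5), the average of the $Z_{r_j}$ has second moment at most $(CK+1)R^2/J\le\delta^2R^2/4$. Average (4) over $j$ and apply Lemma 12. ∎

### 3.4 Step 3. The likelihood of the starting point

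We do not yet know that the walk satisfies (3). We therefore measure all errors against its number of crossings, which we bound at the end.

An *entrance into $(y,r)$* is a path from distance $2r$ of $y$ to distance $r$, whose other vertices are at distances strictly in between. Let $h_{y,r}(x)$ be the expected number of entrances by the walk from $x$. By Corollary 5, it is harmonic off $Q(y,2r)$. Set
$$\kappa(r)=\sup_y\ \limsup_{\Lambda\uparrow\mathbb Z^3}\ \max_{|x-y|=3r}h_{y,r}(x),\qquad\bar\kappa=\bar\kappa(R)=1\vee\max_{r\le R}\kappa(r).$$
These are finite by Theorem 2. For each $R$, we take $\Lambda$ sufficiently large. The maximum principle then gives, throughout the region we use,
$$h_{y,r}(x)\le C\bar\kappa\,\frac r{|x-y|}\qquad(r\le R,\ |x-y|\ge3r).\tag{6}$$

Fix a starting point $x$, an annulus $\mathcal A=\{c_0R\le|v-x|\le C_0R\}$, and a bounded number of pairs $(y_i,r_i)$ with $cR\le r_i\le R$. A *mark* is a time at which an entrance into one of them ends. Let $\mathsf M(E)$ be the expected number of marks with property $E$.

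Each entrance into $(y_i,r_i)$ contains an entrance into one of boundedly many cubes of radius $r_i/100$, at distance at least $r_i/10$ from $x$. So each pair contributes at most $C\bar\kappa$ to the total mass of $\mathsf M$, with $C$ universal. Let $\mathsf M'$ be the same measure for a starting point $x'$ with $2C_0R\le|x'-x|\le3C_0R$.

An *$r$-departure* is a path that starts on a coordinate plane at a level in $r\mathbb Z$, does not return to that plane, and ends on first reaching distance $r$ from its start. A *piece* is a path in $\mathcal A$ that begins with an $r$-departure, ends with an entrance into some $(y_i,r_i)$, and contains at most $m$ such entrances. By Corollary 5, the marks at which a given piece $\gamma$ ends have $\mathsf M$-mass $H_\gamma(x)$ and $\mathsf M'$-mass $H_\gamma(x')$. Put $\bar H_\gamma=H_\gamma(x)+H_\gamma(x')$.

**Lemma 13.** *Fix $m$ and $\epsilon>0$, and let $r/R$ be a sufficiently small constant. Outside a set of marks of mass $o(\bar\kappa)$ under $\mathsf M+\mathsf M'$, every piece $\gamma$ ending at the mark satisfies*
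$$\big|\,\|x'-\gamma_0\|H_\gamma(x')-\|x-\gamma_0\|H_\gamma(x)\,\big|\le\epsilon R\,\bar H_\gamma.\tag{7}$$

*Proof.* Departures from one plane occupy disjoint time intervals, and each contains an entrance at scale $r/100$. By (6), $\sum_\beta\bar H_\beta\le C\bar\kappa$, where $\beta$ ranges over the departures starting in $\mathcal A$. Constants may now depend on $r/R$.

For $\beta$ starting at $z$, let $O_\beta$ be the event that the walk from $z$ begins with $\beta$, and that a directed path reaches $z$ from distance $10r$. Lemma 8(ii) and Harnack's inequality give $\mu_z(O_\beta)\le CH_\beta(x)$. Hence
$$\sum_\beta\mu_z(O_\beta)\le C\bar\kappa.\tag{8}$$
The conditioned measure $\mu_z(\cdot\mid O_\beta)$ is free outside $Q(z,10r)$.

Fix a test function $\chi$ on a scale comparable to $R$, at a fixed rescaled position relative to $z$, whose tenfold enlarged support cube misses $Q(z,10r)$. We claim that
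$$\frac1{R\bar H_\gamma}\sum_yH_\gamma(y)\Delta\chi(y)\longrightarrow0\tag{9}$$
for all pieces ending at marks outside a set of mass $o(\bar\kappa)$.

Take the scales of Proposition 11 for $K+1$ and a small $\delta$. Apart from boundedly many cells near its start, each cell visited by a piece requires an entrance at the scale of that cell. Each time belongs to pieces ending at $O(m)$ different marks. By (6), the sum over marks of $\sum_j\varepsilon_j^2n_j$, computed for the longest piece, has expectation at most $CJ\bar\kappa$. Here $C$ does not depend on the $\varepsilon_j$. So the marks with a piece violating (3) have mass at most $C\bar\kappa/K$.

A piece with $\bar H_\gamma>0$ repeats no directed edge, by Lemma 6(ii), since it avoids $x$ and $x'$. For $i\le m$, stop the walk from $z$ at the end of its $i$th entrance. Stop it earlier if it leaves $\mathcal A$, is about to repeat an edge, or violates (3). Apply Proposition 11 under $\mu_z(\cdot\mid O_\beta)$, with $U$ the sign of the conditional mean of $\Psi$ given the stopped path. Summing over $i$ and $\beta$, and using (8), we get
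$$\sum_{\gamma\text{ satisfying }(3),\ \bar H_\gamma>0}\Big|\sum_yH_\gamma(y)\Delta\chi(y)\Big|\le C\delta R\bar\kappa+CR^4\sum_\beta\mu_z(O_\beta,\text{ crowded}).$$
By Lemma 4, the last sum is at most
$$\sum_{z\in\mathcal A}\ \sum_{|y-z|=10r}\mathbb E_y[\#\{t:X_t=z\};\ X\text{ crowded}].$$
This is $R^{-\omega(1)}$, by (2), Cauchy–Schwarz and Lemma 10 with $\nu=\delta_z$. Markov's inequality, followed by $\delta\to0$ and $K\to\infty$, proves (9).

Next, $\sum_\gamma H_\gamma(y)\le mH_\beta(y)$, where the sum is over the pieces beginning with $\beta$. By Harnack's and Markov's inequalities, the rescaled functions $H_\gamma/\bar H_\gamma$ are locally bounded in $L^1$ outside $Q(z,11r)$, except for marks of mass an arbitrarily small multiple of $\bar\kappa$.

Take any sequence of pieces obeying these bounds, and obeying (9) for a countable dense family of test functions. By Weyl's lemma, every subsequential limit of the rescaled functions is nonnegative and harmonic outside the rescaled cube $Q(z,11r)$. The limit tends to zero at infinity, by the maximum principle outside $\mathcal A$. Convergence is pointwise at $x$ and $x'$, because $H_\gamma$ is harmonic in macroscopic neighbourhoods of these points.

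Such a limit equals a constant times $\|\cdot-z\|^{-1}$ at $x$ and $x'$, up to a relative error $O(r/(c_0R))$. This gives (7). ∎

### 3.5 Step 4. Reading the trajectory backward

For a mark $T$, let $Y_n=X_{T-n}$. Let $\mathsf B_y$ be the law of Brownian motion from $y$ conditioned to end at $x$, that is, its Doob transform by $\|\cdot-x\|^{-1}$.

**Proposition 14.** *Let $\sigma$ be a stopping time of $Y$ by which the final entrance has been read. Let $E$ be an event determined at time $\sigma$, on which $Y[0,\sigma]$ lies in $\mathcal A$ and contains boundedly many marks. Then, on $E$, the curve $Y$ after time $\sigma$ has asymptotically the law $\mathsf B_{Y_\sigma}$, as long as it stays a fixed multiple of $R$ away from $\partial\mathcal A$. For bounded Lipschitz functions of the rescaled curve, the error under $\mathsf M$ is $o(\bar\kappa)$.*

*Proof.* Fix a small $\alpha$, and let $\sigma'$ be the next exit time of $Y$ from the ball $B(Y_\sigma,\alpha R)$. Delay each of $\sigma$ and $\sigma'$ until $X[T-n,T]$ begins with an $r$-departure. This moves $Y$ by at most $10r$. Indeed, once a coordinate has changed by $10r$, the last forward visit to a suitable plane in between starts a departure. At both delayed times, the path read so far is a piece, for a fixed $m$.

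Summing $H_\gamma(x')$ over the pieces in $E$ gives $\mathsf M'(E)$ at either time. Let $g(y)=\|x-y\|/\|x'-y\|$. Apply Lemma 13 and then let $\epsilon\to0$. We obtain
$$\mathsf M\big[1_E\,(g(Y_{\sigma'})-g(Y_\sigma))\big]=o(\bar\kappa).$$

As $x'$ ranges over an open set outside a ball, the functions $\|x'-\cdot\|^{-1}$ span a dense subspace of the continuous functions on its boundary. Indeed, a signed measure on the sphere that annihilates them has zero exterior potential, and so it vanishes. Split $E$ according to the approximate position of $Y_\sigma$. The identities above then identify the asymptotic conditional law of $Y_{\sigma'}$: it is surface measure weighted by $\|\cdot-x\|^{-1}$. This is the exit law under $\mathsf B_{Y_\sigma}$.

Iterate for any fixed number of balls. For small $\alpha$, each ball adds boundedly many marks. The successive exit points therefore converge to those of the conditioned Brownian motion, which leaves $\mathcal A$ after finitely many balls. Both curves are within $O(\alpha R)$ of the polygon through their exit points. Let $\alpha\to0$. ∎

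We also apply this to events defined by the hitting of cubes. These are continuity events for the limit.

### 3.6 Conclusion: proof of Theorem 3

**Returns to the start.** Let $0<4b<a\le1$, and use the single pair $(x,bR)$ for the marks. Under $\mathsf B_y$, the distance to $x$ is a nonnegative supermartingale. From distance $2bR$, the process therefore reaches distance $aR$ with probability at most $Cb/a$. Proposition 14 gives
$$\mathbb E_x\#\{\text{passages from distance $aR$ of $x$ to distance }bR\}\le C\frac ba\,\bar\kappa+o(\bar\kappa).\tag{10}$$

**The function $\kappa$ is bounded.** Otherwise, choose $R\to\infty$ with $\kappa(R)=\bar\kappa(R)\to\infty$. Choose $x,y$ with $|x-y|=3R$, and an arbitrarily large $\Lambda$, such that $h_{y,R}(x)\ge\bar\kappa/2$. Use the pair $(y,R)$ for the marks.

From distance $2R$ of $y$, the conditioned Brownian motion reaches $x$ inside $Q(x,10R)\setminus Q(y,R)$ with probability at least a universal $c$. By Proposition 14, there is a mass at least $c\bar\kappa/2-o(\bar\kappa)$ of marks whose reversed path reaches $Q(x,bR)$ without touching $Q(y,R)$ again. Any two such marks are separated by a passage counted in (10), with $a=1$. Hence
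$$c\bar\kappa/2\le1+Cb\,\bar\kappa+o(\bar\kappa),$$
which is false for small $b$. So $\bar\kappa$ is bounded, and all the errors above are $o(1)$. The hitting estimate stated in the introduction now follows from (6).

**Identification of the limit.** Let $x=0$ and fix a large integer $K$. Use for the marks the cubes of radius $R$ centred at the points of $R\mathbb Z^3$ of norm $(K+1)R$. The first mark is the exit time from $(-KR,KR)^3$. Let $\sigma$ be the first time at which $|Y|=KR/2$, and let $E$ be the event that $Y[1,\sigma]$ stays in this open cube.

A mark is the first one exactly when $E$ holds and $Y$ stays in the cube after time $\sigma$. By (10), up to a mass $Cb/a+o(1)$, this is the same as asking that $E$ holds and that $Y$ reaches $Q(0,bR)$ inside the cube. Up to the same error, the remainder of $Y$ then stays in $Q(0,aR)$.

Apply Proposition 14, and let $b\to0$ and then $a\to0$. For the first mark $T$, every sequence of values of $R$ has a subsequence along which $X[0,T-\sigma]/R$ converges in law. By time reversal of conditioned Brownian motion [6], the limit is a mixture, over points $y$ with $|y|=K/2$, of Brownian motions from $0$ in $(-K,K)^3$ conditioned to end at $y$.

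Let $G_K$ be the Green function of that cube. Up to its exit from $(-1,1)^3$, at a point $w$, each of these processes has density
$$\frac{G_K(w,y)}{G_K(0,y)}=1+O(1/K)$$
with respect to Brownian motion.

Finally, the walk stopped on leaving $(-R,R)^3$ depends on finitely many rotors. Its law in a sufficiently large $\Lambda$ is therefore within $o(1)$ of its law under $\mathsf{UST}$. Letting $K\to\infty$ proves Theorem 3. ∎
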